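\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\norme}[1]{\left\| #1 \right\|}
\newcommand{\scalar}[1]{\left\langle #1 \right\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{The dynamical sine-Gordon model is global and ergodic up to $8\pi$}
\author{Claude}
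\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the dynamical sine-Gordon model with parameter $\beta$ on the two-dimensional torus. It is locally well posed for $\beta^2<8\pi$, and global existence has been established for $\beta^2<6\pi$. We show that solutions never explode, for all $\beta^2<8\pi$ and at any coupling. With a positive mass, there is a unique invariant measure, the transition probabilities have strictly positive densities with respect to it, and they converge to it exponentially fast in total variation. Global existence comes from the comparison principle and the periodicity of the sine. Positivity, and through it ergodicity, comes from a strategy that Aru, Jego and Junnila devised for imaginary multiplicative chaos.
\end{abstract}

\section{Introduction}

Let $\xi$ be a space-time white noise on $\R\times\T^2$, where $\T^2=\R^2/\Z^2$. Fix $\beta>0$, a coupling $\lambda\in\R$ and a mass $m\geq0$. The dynamical sine-Gordon model is the formal equation
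\[
\cL u=\lambda :\!\sin(\beta u)\!:+\,\xi,\qquad \cL=\partial_t-\tfrac12\Delta+m.
\]
Our only assumption on the parameters is that the equation is subcritical:
\begin{equation}\label{E:subcritical}
\beta^2<8\pi.
\end{equation}
One gives it a meaning through the approximations
\begin{equation}\label{E:approx}
\cL u_\eps=\lambda C_\eps\sin(\beta u_\eps)+\xi_\eps,\qquad u_\eps(0)=u_0.
\end{equation}
Here $\xi_\eps=\rho_\eps*\xi$ and $\rho_\eps(t,x)=\eps^{-4}\rho(t/\eps^2,x/\eps)$, where $\rho$ is smooth, compactly supported, even in each space variable and of integral one. The constant $C_\eps=C_{\beta,\rho}\,\eps^{-\beta^2/4\pi}$ is the one from \cite{CHS}. The state space is the H\"older--Besov space $\cC^\eta$, which we define as the completion of $C^\infty(\T^2)$ for the norm
\[
\norme{x}_\eta=\sup_{0<t\leq1}t^{-\eta/2}\|e^{t\Delta/2}x\|_\infty.
\]
The exponent $\eta<0$ is fixed, and close enough to $0$ in terms of $\beta$.

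Hairer and Shen \cite{HS} for $\beta^2<16\pi/3$, and then Chandra, Hairer and Shen \cite{CHS} under \eqref{E:subcritical}, proved that $u_\eps$ converges up to a possible explosion time. To our knowledge, both the absence of explosion and the long-time behaviour have remained open for $6\pi\leq\beta^2<8\pi$. We start by ruling out explosion.

\begin{theorem}\label{T:global}
For every $u_0\in\cC^\eta$ and $T<\infty$, the solutions $u_\eps$ of \eqref{E:approx} converge in probability in $C([0,T],\cC^\eta)$. The limit $u$ is a Markov process. For all $p<\infty$ and as $t\to\infty$, the moment $\E\norme{u(t)}_\eta^p$ is $O(1)$ if $m>0$ and $O(t^p)$ if $m=0$.
\end{theorem}

Write $P_t(u_0,\cdot)$ for the law of $u(t)$. The next result says that these laws have positive densities, both with respect to each other and after projection to finite dimensions.

\begin{theorem}\label{T:positivity}
Let $t>0$.
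\begin{enumerate}[label=(\roman*)]
\item The measures $P_t(u_0,\cdot)$, $u_0\in\cC^\eta$, are mutually absolutely continuous.
\item Let $\varphi_1,\dots,\varphi_n\in C^\infty(\T^2)$ be linearly independent. Then $Y=(\scalar{u(t),\varphi_i})_{i\leq n}$ has a density on $\R^n$. For every $R>0$ there is $c>0$ such that, whenever $\norme{u_0}_\eta\leq R$, this density is at least $c$ almost everywhere on the ball $B(0,R)$.
\end{enumerate}
\end{theorem}

A quantitative form of (i) leads to ergodicity. We use the convention $\norme{\mu-\mu'}_{\rm TV}=\sup_B|\mu(B)-\mu'(B)|$.

\begin{theorem}\label{T:ergodic}
Let $m>0$. The process $u$ has a unique invariant probability measure $\nu$, and there are $C,c,p>0$ such that
\[
\norme{P_t(u_0,\cdot)-\nu}_{\rm TV}\leq C(1+\norme{u_0}_\eta)^p e^{-ct},\qquad t\geq0,\quad u_0\in\cC^\eta.
\]
\end{theorem}

Since $\nu=\int P_t(x,\cdot)\,\nu(dx)$, Theorem \ref{T:positivity} shows that each $P_t(u_0,\cdot)$ has a $\nu$-almost everywhere positive density with respect to $\nu$. It also shows that the finite-dimensional marginals of $\nu$ have densities which are locally bounded away from zero.

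\medskip

Two natural statements are not proved here. When $m=0$, the dynamics commutes with the addition of $2\pi/\beta$, so ergodicity should be asked modulo such constants. Theorems \ref{T:global} and \ref{T:positivity} cover this case, but we do not construct an invariant measure for it. When $m>0$, we do not identify $\nu$ with a limit of regularised Gibbs measures, because the approximations \eqref{E:approx} are not reversible.

\medskip

Global existence is elementary for $\beta^2<4\pi$. Chandra, de Lima Feltes and Weber \cite{CFW} went slightly beyond $4\pi$, and the best previous result we know of is that of Bringmann and Cao \cite{BC}, for $\beta^2<6\pi$. The same threshold appears in the log-Sobolev inequality of Bauerschmidt and Bodineau \cite{BB} and in the construction of the measure by Gubinelli and Meyer \cite{GM}. See also \cite{GHOZ} for stochastic quantisation below $4\pi$, \cite{DH} for the static model at weak coupling below $8\pi$, and \cite{attractors} for attractors and synchronisation. For other singular SPDEs, existence of densities is studied in \cite{CFG,GL,Sch}, the strong Feller property in \cite{HM18}, and exponential mixing in \cite{TW}.

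\medskip

Our method also determines the support of the solution. The general support theorem of Hairer and Sch\"onbauer \cite{HSch} concerns models built from Gaussian noises, whereas the sine-Gordon model is built from an imaginary chaos.

\begin{proposition}\label{P:support}
For all $T>0$ and $u_0\in\cC^\eta$, the support of the law of $u$ in $C([0,T],\cC^\eta)$ is the set of all paths starting from $u_0$. In particular, when $m>0$, the support of $\nu$ is $\cC^\eta$.
\end{proposition}

We outline the arguments in Section \ref{SS:strategy}. In Section \ref{SS:setup} we state Proposition \ref{P:local}, a short-time estimate which contains all that we need from regularity structures. Section \ref{SS:deterministic} gives a deterministic a priori bound. Sections \ref{SS:global}--\ref{SS:ergodic} prove the results above assuming Proposition \ref{P:local}, which is derived from \cite{CHS,H14} in Section \ref{SS:local}.

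\subsection{High level strategy}\label{SS:strategy}

Aru, Jego and Junnila \cite{AJJ} proved that imaginary multiplicative chaos has an everywhere positive density. They choose two Cameron--Martin directions along which a deterministic reference map is a diffeomorphism onto a neighbourhood of the target. They show that, with positive probability, the rest of the field perturbs this map only slightly. They then integrate over the two chosen coordinates. We carry this scheme over to the dynamics as follows.

\begin{itemize}[leftmargin=*]
\item We write $u=\Phi+v$, with $\Phi$ Gaussian and stationary. A Cameron--Martin shift of $\xi$ becomes a forcing term in the equation for $v$, and the reference map is the response of the heat equation to this forcing.
\item In \cite{AJJ}, the perturbation is small because the chaos is conditioned to be nearly deterministic. Here this would mean conditioning on every tree of the model, and their number diverges as $\beta^2\to8\pi$. Instead, we place the forcing in a short time window, where the nonlinearity is a perturbation with a small Lipschitz constant.
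\item With $n$ directions, the fixed point argument behind the inverse function theorem gives Theorem \ref{T:positivity}(ii). To reach a prescribed \emph{field} we need infinitely many directions, and the forcing must be adapted. We therefore spread the iteration over a sequence of shrinking windows. This gives Theorem \ref{T:positivity}(i) and the small sets needed in Harris' theorem.
\item All of this requires an a priori bound on $v$, which has a different source. The equation preserves order, and the sine has period $2\pi/\beta$. So $v$ can be compared with solutions restarted from multiples of $2\pi/\beta$, and the local theory is only ever applied to zero initial data.
\end{itemize}

Shifting the noise until two solutions meet is a known device, see \cite{ATW} for diffusions and \cite{HM18} for singular SPDEs. Combining monotonicity with periodicity is the classical way to bound the displacement of a circle map, and comparison arguments were used for a singular SPDE in \cite{CFG}.

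\subsection{Setup}\label{SS:setup}

Let $S_t=e^{t(\Delta/2-m)}$. Our choice of norm gives
\begin{equation}\label{E:heat}
\norme{x}_\eta\leq\norme{x}_\infty,\qquad \norme{S_tx}_\eta\leq\norme{x}_\eta,\qquad \norme{S_tx}_\infty\leq t^{\eta/2}\norme{x}_\eta\quad(0<t\leq1).
\end{equation}
Constants $C$ may depend on $\beta,\lambda,m,\eta,\rho$, and may change from line to line.

As in \cite{HS,CHS}, let $K$ be a compactly supported, non-anticipative truncation of the heat kernel of $\partial_t-\frac12\Delta$. Set
\[
\Phi_\eps=K*\xi_\eps,\qquad \Psi_\eps=C_\eps e^{i\beta\Phi_\eps},\qquad g_\eps=\xi_\eps-\cL\Phi_\eps.
\]
The field $g_\eps+m\Phi_\eps$ is the convolution of $\xi_\eps$ with a smooth compactly supported kernel. Hence $\Phi_\eps$ and $g_\eps$ converge to stationary Gaussian fields $\Phi$ and $g$ in $L^p(\P;C(I,\cC^\eta))$, for every $p<\infty$ and every compact interval $I$.

For a starting time $s$, an initial condition $x\in\cC^\eta$ and a bounded measurable forcing $f$, consider
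\begin{equation}\label{E:v}
\cL v=\lambda\Im(\Psi_\eps e^{i\beta v})+g_\eps+f,\qquad v(s)=x.
\end{equation}
For $\eps>0$ the nonlinearity is bounded and Lipschitz on bounded time intervals, so there is a unique global mild solution $v_\eps$. Taking $s=0$, $x=u_0-\Phi_\eps(0)$ and $f=0$ gives $u_\eps=\Phi_\eps+v_\eps$. On a window $[s,s+\delta]$ we split the solution as
\begin{equation}\label{E:split}
v_\eps=w[x,f]+r_\eps[x,f],\qquad w[x,f](t)=S_{t-s}x+\int_s^tS_{t-\tau}f(\tau)\,d\tau,
\end{equation}
and we measure the data by
\[
[x,f]_\delta=\norme{x}_\eta+\delta\norme{f}_{L^\infty([s,s+\delta]\times\T^2)}.
\]

\begin{proposition}\label{P:local}
There are $\kappa\in(0,1)$ and $q\geq1$ with the following property. From any sequence tending to $0$ one can extract a subsequence $(\eps_k)$, and find identically distributed random variables $N_j\geq1$, $j\in\Z$, with moments of all orders, such that the following holds almost surely.

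The fields $\Phi_{\eps_k}$ converge to $\Phi$ in $C(\R,\cC^\eta)$, and $\norme{\Phi_{\eps_k}(t)}_\eta\leq N_j$ for $t\in[j,j+1]$. Moreover, let
\[
s\in[j,j+1],\qquad A\geq2,\qquad 0<\delta\leq(AN_j)^{-q},
\]
and consider data satisfying $[\,\cdot\,,\cdot\,]_\delta\leq A$. Then, in the supremum norm of $[s,s+\delta]\times\T^2$:
\begin{enumerate}[label=(\alph*)]
\item $\norme{r_{\eps_k}[x,f]}_\infty\leq\delta^\kappa$;
\item $\norme{r_{\eps_k}[x,f]-r_{\eps_k}[x',f']}_\infty\leq\delta^\kappa\,[x-x',f-f']_\delta$;
\item if $x_k\to x$ in $\cC^\eta$ and $f_k\to f$ in measure, then $r_{\eps_k}[x_k,f_k]$ converges to a limit $r[x,f]$, which does not depend on the sequences $(\eps_k)$, $(x_k)$, $(f_k)$.
\end{enumerate}
\end{proposition}

We fix such a sequence $(\eps_k)$ and work on the corresponding event of full probability. Let
\[
\ell=2\pi/\beta.
\]
Multiplying all the $N_j$ by a constant preserves the proposition, so we may assume that
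\begin{equation}\label{E:delta0}
\big((2+2\ell)N_j\big)^{-q\kappa}\leq\ell/2.
\end{equation}

\section{Proofs}

\subsection{A deterministic result}\label{SS:deterministic}

For $\eps>0$, equation \eqref{E:v} has the following two properties.

\begin{itemize}[leftmargin=*]
\item \emph{Periodicity.} If $v$ is the solution with data $(x,f)$ and $i\in\Z$, then $v+i\ell$ is the solution with data $(x+i\ell,f+mi\ell)$.
\item \emph{Comparison.} If $x'-x$ is a bounded nonnegative function and $f'\geq f$, then the corresponding solutions satisfy $v'\geq v$. Indeed, $\cL(v'-v)=Q\,(v'-v)+f'-f$ for a potential $Q$ with $|Q|\leq|\lambda|\beta C_\eps$, and this linear equation preserves positivity.
\end{itemize}

\begin{lemma}\label{L:apriori}
Let $\eps=\eps_k$ and $j\leq s\leq t\leq j+1$, and let $v$ solve \eqref{E:v} with $x$ bounded. Then
\begin{equation}\label{E:growth}
\norme{v(t)}_\infty\leq\norme{x}_\infty+CN_j^q+2\norme{f}_\infty.
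\end{equation}
If $m>0$ and $f=0$, then
\begin{equation}\label{E:decay}
\norme{v(t)}_\infty\leq e^{-m(t-s)/2}\norme{x}_\infty+CN_j^q.
\end{equation}
The constant $C$ does not depend on $k$.
\end{lemma}

\begin{proof}
We bound $v$ from above. The lower bound is obtained by reversing all the signs, which is possible because Proposition \ref{P:local}(a) is a two-sided estimate.

Let $\delta_0=((2+2\ell)N_j)^{-q}$. Suppose that $v(s')\leq i\ell$ for some $s'\in[s,j+1]$ and some integer $i\geq0$. Let $b\in\R$ and $\delta>0$ satisfy
\[
f-mi\ell\leq b,\qquad \delta\leq\delta_0,\qquad \delta|b|\leq2\ell.
\]
By periodicity and comparison, $v-i\ell$ lies below the solution started at time $s'$ with data $(0,b)$. These data have size at most $2\ell$, however large $i$ is. Proposition \ref{P:local}(a) and \eqref{E:delta0} therefore give
\begin{equation}\label{E:step}
v(s'+\tau)\leq i\ell+b\int_0^\tau e^{-m\sigma}\,d\sigma+\frac\ell2,\qquad 0\leq\tau\leq\delta.
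\end{equation}

To prove \eqref{E:growth}, take $b=\norme{f}_\infty$ and $\delta=\min(\delta_0,\ell/(2b))$. Then \eqref{E:step} shows that $v\leq(i+1)\ell$ on $[s',s'+\delta]$. Starting from $i=\lceil\norme{x}_\infty/\ell\rceil$ and making $\lceil(t-s)/\delta\rceil$ steps, we obtain
\[
v(t)\leq\norme{x}_\infty+2\ell+\ell/\delta\leq\norme{x}_\infty+2\ell+\ell/\delta_0+2\norme{f}_\infty.
\]

To prove \eqref{E:decay}, let $i_0=\max(4,\lceil2/(m\delta_0)\rceil)$, so that $i_0\leq CN_j^q$. For $i\geq i_0$, take $b=-mi\ell$ and $\delta=2/(mi)$. Since
\[
i(1-e^{-2/i})\geq2-2/i\geq3/2,
\]
the bound \eqref{E:step} shows that $v\leq(i+\frac12)\ell$ on $[s',s'+\delta]$ and that $v(s'+\delta)\leq(i-1)\ell$. In other words, the solution goes down one level in time $2/(mi)$.

Start from the level $i_1=\max(i_0,\lceil\norme{x}_\infty/\ell\rceil)$. If the time $t$ falls within the step from a level $i>i_0$, then
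\[
t-s\leq\sum_{n=i}^{i_1}\frac2{mn}\leq\frac2m\log\frac{i_1}{i-1},
\qquad\text{hence}\qquad i\leq1+i_1e^{-m(t-s)/2}.
\]
Once the level $i_0$ is reached, we repeat the step with $i=i_0$, which keeps $v$ below $(i_0+\frac12)\ell$. In both cases $v(t)\leq e^{-m(t-s)/2}\norme{x}_\infty+(2i_0+3)\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{T:global} assuming Proposition \ref{P:local}}\label{SS:global}

For later use, we allow a forcing term.

\begin{lemma}\label{L:global}
Almost surely, the following holds for all $s<T$. Let $x_k\to x$ in $\cC^\eta$, and let $f_k$ be uniformly bounded and converge to $f$ in measure. Then the solutions of \eqref{E:v} with $\eps=\eps_k$ and data $(x_k,f_k)$ converge in $C([s,T],\cC^\eta)$, and uniformly on compact subsets of $(s,T]\times\T^2$.

The limit $v[s,x,f]$ does not depend on the approximating sequences, and it is continuous in $x$. For $s<s'$, it coincides after time $s'$ with the solution restarted from its value at $s'$. It satisfies Proposition \ref{P:local}(a),(b), Lemma \ref{L:apriori}, periodicity and comparison.
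\end{lemma}

\begin{proof}
By Proposition \ref{P:local}(c) and \eqref{E:heat}, the convergence holds on a first window $[s,s+\delta]$, and the values at time $s+\delta$ converge uniformly on $\T^2$. By \eqref{E:growth}, the solutions are then bounded on $[s+\delta,T]\times\T^2$, uniformly in $k$. So there is a $\delta'>0$, independent of $k$, such that Proposition \ref{P:local} applies on every window of length $\delta'$ starting in $[s+\delta,T]$. Finitely many applications of (c) give the convergence and the independence of the sequences, and finitely many applications of (b) give the continuity in $x$. The remaining properties hold for each $k$ and pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:global}]
Set
\[
v=v[0,u_0-\Phi(0),0],\qquad u=\Phi+v.
\]
By Lemma \ref{L:global}, $u_{\eps_k}\to u$ almost surely. Every sequence tending to $0$ has a subsequence to which this applies, with the same limit. Hence $u_\eps\to u$ in probability.

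For $s<t$ and $y\in\cC^\eta$, let $u^{s,y}(t)=\Phi(t)+v[s,y-\Phi(s),0](t)$. This is the limit of the solutions of \eqref{E:approx} started from $y$ at time $s$. These only involve the noise on $[s-C\eps^2,t+C\eps^2]$. Therefore $u^{s,y}(t)$ is, up to null sets, a function of the noise on $[s,t]$, and its law depends only on $y$ and $t-s$. It is continuous in $y$, and $u(t)=u^{s,u(s)}(t)$. This proves the Markov property.

For the moments, take $A=2+\norme{u_0}_\eta+N_0$ and $\delta=(AN_0)^{-q}$. By \eqref{E:heat} and Proposition \ref{P:local}(a), we have $\norme{v(\delta)}_\infty\leq A\delta^{\eta/2}+1\leq2(AN_0)^{q+1}$. Then \eqref{E:growth} gives
\begin{equation}\label{E:time1}
\norme{v(1)}_\infty\leq C(1+\norme{u_0}_\eta)^{q+1}N_0^{2q+2}.
\end{equation}
We now iterate Lemma \ref{L:apriori} over unit intervals. For $t\geq1$ we get $\norme{v(t)}_\infty\leq\norme{v(1)}_\infty+C\sum_{1\leq j\leq t}N_j^q$. When $m>0$ we get the better bound
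\begin{equation}\label{E:longtime}
\norme{v(t)}_\infty\leq e^{-m(t-1)/2}\norme{v(1)}_\infty+C\sum_{1\leq j\leq t}e^{-m(t-j)/2}N_j^q.
\end{equation}
Minkowski's inequality and the stationarity of $\Phi$ conclude the proof.
\end{proof}

We record a variant of \eqref{E:time1}. Given $T,R,\theta>0$, choose $N_*$ so that
\begin{equation}\label{E:event}
E=\{N_j\leq N_*\text{ for all }0\leq j\leq T\}\qquad\text{satisfies}\qquad\P(E)\geq1-\theta.
\end{equation}
Using a first window of length at most $T/2$ and then \eqref{E:growth}, we find a deterministic $A\geq2$ such that
\begin{equation}\label{E:A}
\sup_{T/2\leq t\leq T}\norme{v(t)}_\infty\leq A\qquad\text{on }E,\text{ whenever }\norme{u_0}_\eta\leq R.
\end{equation}

\subsection{Proof of Theorem \ref{T:positivity} and Proposition \ref{P:support}}\label{SS:positivity}

Let $(\mathcal F_t)$ be the completed filtration of $\xi$, which is right-continuous. A \emph{control} is a progressively measurable function $h$ on $[0,T]\times\T^2$ that is bounded by a deterministic constant. We extend it by zero to other times, and we write
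\[
v^h=v[0,u_0-\Phi(0),h],\qquad u^h=\Phi+v^h.
\]
The field $\Phi$ is adapted because $K$ is non-anticipative. The process $v^h$ is adapted too: $v^h(t)$ depends on $h$ only up to time $t$, and it is a limit of $\mathcal F_{t+C\eps_k^2}$-measurable variables. We may thus define controls window by window, in terms of the current value of $v^h$.

\begin{lemma}\label{L:shift}
Let $h$ be a control with $|h|\leq M$. Almost surely, $u^h$ is the solution $u$ evaluated at the noise $\xi+h$. For every Borel set $\Gamma\subset C([0,T],\cC^\eta)$,
\begin{equation}\label{E:Girsanov}
\P(u^h\in\Gamma)\leq e^{M^2T/2}\,\P(u\in\Gamma)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $D=\exp(-\xi(h)-\frac12\norme{h}_{L^2}^2)$, where $\xi(h)$ is the It\^o integral. By Girsanov's theorem, $\xi+h$ is a white noise under $D\cdot\P$. Since $\E[D^{-1}]\leq e^{M^2T}$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{E:noise}
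\P(\xi+h\in\cdot\,)\leq e^{M^2T/2}\,\P(\xi\in\cdot\,)^{1/2}.
\end{equation}
In particular, the almost sure convergence $u_{\eps_k}\to u$ remains true at the noise $\xi+h$.

On the other hand, $u_\eps$ evaluated at $\xi+h$ equals $\Phi_\eps+v_\eps$, where $\Phi_\eps$ and $\Psi_\eps$ are built from the \emph{unshifted} noise and $v_\eps$ solves \eqref{E:v} with $f=\rho_\eps*h$. By Lemma \ref{L:global}, this converges to $u^h$ along $(\eps_k)$. The first claim follows, and then \eqref{E:noise} gives \eqref{E:Girsanov}.
\end{proof}

We begin with the finite-dimensional statement, whose proof is the closest to \cite{AJJ}.

\begin{proof}[Proof of Theorem \ref{T:positivity}(ii)]
Write $T=t$, fix $\theta\in(0,1/4]$, and take $E$, $N_*$, $A$ as in \eqref{E:event} and \eqref{E:A}. On $E$ we have $|Y|\leq A'$ for a deterministic $A'$. Let $\mathcal B\subset\R^n$ be the closed ball with centre $0$ and radius $L=2(R+A')$.

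Choose smooth functions $\psi_i$ with $\scalar{\psi_i,\varphi_{i'}}=\1_{i=i'}$. For $a\in\mathcal B$ and $\delta\leq T/2$, define
\[
h_a=\delta^{-1}\1_{[T-\delta,T]}\sum_{i=1}^na_i\psi_i,
\qquad F(a)=\big(\langle u^{h_a}(T),\varphi_i\rangle\big)_{i\leq n}.
\]
Thus $F(0)=Y$. On $E$, the data $(v(T-\delta),h_a)$ have size at most $A+L\sum_i\norme{\psi_i}_\infty$, whatever the value of $\delta$. So Proposition \ref{P:local} applies on $[T-\delta,T]$ once $\delta$ is small.

In the splitting \eqref{E:split}, the part of $F$ that comes from $w$ is affine in $a$. Its matrix has entries $\delta^{-1}\int_0^\delta\scalar{S_\tau\psi_{i'},\varphi_i}d\tau$, so it tends to the identity as $\delta\to0$. By Proposition \ref{P:local}(b), the part that comes from $r$ has Lipschitz constant $O(\delta^\kappa)$. We can therefore fix a deterministic $\delta$ such that
\begin{equation}\label{E:perturbation}
a\longmapsto F(a)-Y-a\quad\text{is $\tfrac12$-Lipschitz on $\mathcal B$, on the event $E$.}
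\end{equation}
On $E$, the map $F$ is then injective on $\mathcal B$, it is $\frac32$-Lipschitz, and its inverse is $2$-Lipschitz. For $|z|\leq R$, the map $a\mapsto z-F(a)+a$ is a contraction of $\mathcal B$ into itself. Hence $F(\mathcal B)\supset B(0,R)$.

\smallskip
\emph{Absolute continuity.} Let $B$ be a Lebesgue-null Borel set. On $E$, the set $F^{-1}(B)\cap\mathcal B$ is null. By Fubini's theorem, $\P(F(a)\in B)\leq\theta$ for almost every $a\in\mathcal B$. By Lemma \ref{L:shift}, $F(a)$ is $Y$ evaluated at $\xi+h_a$, so its law tends to that of $Y$ in total variation as $a\to0$. Thus $\P(Y\in B)\leq\theta$, and $\theta$ is arbitrary.

\smallskip
\emph{Lower bound.} Let $B\subset B(0,R)$ be a Borel set. Choose $M$ so that the event $G=\{\sup_{a\in\mathcal B}|\xi(h_a)|\leq M\}$ has probability at least $3/4$. On $G$ we have $(\xi+h_a)(h_a)\leq M'$ for all $a\in\mathcal B$, where $M'=M+\sup_{a\in\mathcal B}\norme{h_a}_{L^2}^2$. By the Cameron--Martin formula,
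\[
\P(F(a)\in B,\ G)\leq\E\Big[\1_{Y\in B}\,\1_{\xi(h_a)\leq M'}\,e^{\xi(h_a)-\frac12\norme{h_a}_{L^2}^2}\Big]\leq e^{M'}\,\P(Y\in B).
\]
Integrating over $a\in\mathcal B$, we obtain
\[
e^{M'}|\mathcal B|\,\P(Y\in B)\geq\E\big[\1_{E\cap G}\,|F^{-1}(B)\cap\mathcal B|\big]\geq\tfrac12\left(\tfrac23\right)^n|B|.
\]
All the constants are uniform over $\norme{u_0}_\eta\leq R$, which concludes the proof.
\end{proof}

We now steer the whole field.

\begin{lemma}\label{L:steer}
For all $T,R,\theta>0$ there is $C_*<\infty$ such that, whenever $\norme{u_0}_\eta,\norme{u_0'}_\eta\leq R$ and $B\subset\cC^\eta$ is a Borel set,
\begin{equation}\label{E:Harnack}
P_T(u_0,B)\leq\theta+C_*\,P_T(u_0',B)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Take $E$, $N_*$, $A$ as in \eqref{E:event} and \eqref{E:A}. Fix $\delta>0$ with
\[
\delta\leq T/2,\qquad \delta\leq(5AN_*)^{-q},\qquad \delta^\kappa\leq1/8.
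\]
For $n\geq0$, let $t_n=T-2^{-n}\delta$ and $\delta_n=t_{n+1}-t_n=2^{-n-1}\delta$.

Let $v$ be the uncontrolled remainder associated with $u_0$. Let $v'$ be the remainder associated with $u_0'$ and with the following control $h$. We set $h=0$ before $t_0$. Given $h$ up to time $t_n$, let $d_n=v(t_n)-v'(t_n)$ and
\[
h(t)=\delta_n^{-1}S_{t-t_n}d_n\;\1_{\{\norme{d_n}_\infty\leq2A\,4^{-n}\}},\qquad t_n\leq t<t_{n+1}.
\]
This is a control, since it is adapted and $|h|\leq4A/\delta$.

We claim that, on $E$, we have $\norme{d_n}_\infty\leq2A\,4^{-n}$ for all $n$. For $n=0$ this follows from \eqref{E:A}. Suppose it holds for some $n$. On the window $[t_n,t_{n+1}]$, the data $(v(t_n),0)$ and $(v'(t_n),h)$ have size at most $5A$, and their difference has size at most $2\norme{d_n}_\infty$. Their linear parts agree at the end of the window, because
\[
S_{\delta_n}v'(t_n)+\int_{t_n}^{t_{n+1}}S_{t_{n+1}-\tau}h(\tau)\,d\tau=S_{\delta_n}v'(t_n)+S_{\delta_n}d_n=S_{\delta_n}v(t_n).
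\]
So Proposition \ref{P:local}(b) gives $\norme{d_{n+1}}_\infty\leq2\delta_n^\kappa\norme{d_n}_\infty\leq\frac14\norme{d_n}_\infty$, which proves the claim.

Both $v$ and $v'$ are continuous at time $T$ by Lemma \ref{L:global}. Hence $v(T)=v'(T)$ on $E$, and
\[
P_T(u_0,B)\leq\theta+\P(\Phi(T)+v'(T)\in B).
\]
We conclude by applying \eqref{E:Girsanov} with the initial condition $u_0'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:positivity}(i)]
If $P_t(u_0',B)=0$, then \eqref{E:Harnack} gives $P_t(u_0,B)\leq\theta$ for every $\theta>0$. The roles of $u_0$ and $u_0'$ are symmetric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:support}]
Let $z\in C([0,T],\cC^\eta)$ satisfy $z(0)=u_0$, and let $\theta>0$. Put $x=u_0-\Phi(0)$. The random path $t\mapsto z(t)-\Phi(t)-S_tx$ vanishes at time $0$, and the space of such paths has a countable dense subset made of smooth functions. So there are a deterministic smooth function $y$ with $y(0)=0$, and a constant $N_*$, such that the event
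\[
G=\Big\{\sup_{t\leq T}\norme{\Phi(t)+S_tx+y(t)-z(t)}_\eta<\theta/2\Big\}\cap\{N_j\leq N_*\text{ for all }0\leq j\leq T\}
\]
has positive probability.

Let $\delta\leq1$ be a small divisor of $T$, and let $t_n=n\delta$. Writing $e(t)=v^h(t)-S_tx-y(t)$, define a control by
\[
h(t)=\cL y(t)-\delta^{-1}S_{t-t_n}e(t_n)\,\1_{\{\norme{e(t_n)}_\infty\leq1\}},\qquad t_n\leq t<t_{n+1}.
\]
Suppose that $G$ holds and that $\norme{e(t_n)}_\infty\leq\delta^\kappa$, which is true for $n=0$. Then the data $(v^h(t_n),h)$ have size at most $\norme{u_0}_\eta+N_*+\norme{y}_\infty+\norme{\cL y}_\infty+2$, so Proposition \ref{P:local} applies if $\delta$ is small. The splitting \eqref{E:split} reads
\[
e(t)=\Big(1-\frac{t-t_n}\delta\Big)S_{t-t_n}e(t_n)+r(t),\qquad\norme{r}_\infty\leq\delta^\kappa,
\]
for $t\in[t_n,t_{n+1}]$. In particular $\norme{e(t_{n+1})}_\infty\leq\delta^\kappa$. By induction, $\norme{e}_\infty\leq2\delta^\kappa$ on the whole of $[0,T]$.

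For small $\delta$, we deduce that $\sup_{t\leq T}\norme{u^h(t)-z(t)}_\eta<\theta$ on $G$. By \eqref{E:Girsanov}, the same inequality holds for $u$ with positive probability. It follows that every $P_T(u_0,\cdot)$ has full support, and so does any invariant measure.
\end{proof}

\subsection{Proof of Theorem \ref{T:ergodic}}\label{SS:ergodic}

We use Harris' theorem in the following form, see \cite[Theorem 3.6]{Hnotes} and \cite{HM11}. Let $P$ be a Markov kernel, and let $V$ be a finite nonnegative measurable function with $PV\leq\frac12V+C$. Suppose that for every $R$ there is $a>0$ such that $\norme{P(x,\cdot)-P(x',\cdot)}_{\rm TV}\leq1-a$ whenever $V(x)+V(x')\leq R$. Then $P$ has a unique invariant probability measure $\nu$, and $\norme{P^n(x,\cdot)-\nu}_{\rm TV}\leq C(1+V(x))e^{-cn}$ for some $C,c>0$.

\begin{proof}[Proof of Theorem \ref{T:ergodic}]
The bound \eqref{E:time1} is superlinear in $\norme{u_0}_\eta$, so we treat the bounded and the rough parts of the data differently. With $p=q+1$, set
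\[
V(x)=\inf\big\{\norme{x_1}_\infty+\norme{x_2}_\eta^p:\ x=x_1+x_2,\ x_1\in C(\T^2)\big\}.
\]
This function is upper semicontinuous on $\cC^\eta$, hence measurable. It satisfies $V(x)\leq\norme{x}_\eta^p$, and its sublevel sets are bounded in $\cC^\eta$.

Let $u_0=x_1+x_2$ as above, let $\tilde v$ be the remainder associated with the initial condition $x_2$, and let $i=\lceil\norme{x_1}_\infty/\ell\rceil$. Periodicity and comparison give $\tilde v-i\ell\leq v\leq\tilde v+i\ell$. Applying \eqref{E:time1} to $\tilde v$ and taking the infimum over decompositions, we get
\[
\E\norme{v(1)}_\infty\leq C(1+V(u_0)).
\]
Since $V(u(t))\leq\norme{v(t)}_\infty+\norme{\Phi(t)}_\eta^p$, the bound \eqref{E:longtime} yields
\[
P_tV(u_0)\leq Ce^{-mt/2}V(u_0)+C,\qquad t\geq1.
\]
Fix $T$ large enough that $P_TV\leq\frac12V+C$.

Let $x,x'$ belong to a given sublevel set of $V$, and suppose that $\norme{P_T(x,\cdot)-P_T(x',\cdot)}_{\rm TV}>1-a$. Then some Borel set $B$ satisfies $P_T(x,B)>1-a$ and $P_T(x',B)<a$. Lemma \ref{L:steer} with $\theta=1/4$ gives $1-a\leq\frac14+C_*\sqrt a$, which is false for small $a$. Hence Harris' theorem applies to $P_T$, and provides a measure $\nu$.

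For every $t$, the measure $\nu P_t$ is invariant under $P_T$, so $\nu P_t=\nu$. Finally, $\norme{P_t(u_0,\cdot)-\nu}_{\rm TV}$ is nonincreasing in $t$, which extends the exponential bound from multiples of $T$ to all times.
\end{proof}

\subsection{Proof of Proposition \ref{P:local}}\label{SS:local}

This last section is the usual fixed point argument of \cite{H14,HS,CHS}. We go through it because we need to track its dependence on the data and on the length of the window. We use the notation of \cite{H14}, with the parabolic scaling. The probabilistic input is the following.

\begin{theorem}[Chandra, Hairer and Shen \cite{CHS}]\label{T:CHS}
Assume \eqref{E:subcritical}. For some $\alpha\in(\beta^2/4\pi,2)$, there is a regularity structure generated by the polynomials, an integration map $\mathcal I$ for $K$ and two noises $\Xi_c,\Xi_s$ of homogeneity $-\alpha$. It carries stationary random admissible models $Z_\eps$, $\eps\in[0,1]$, with the following properties.
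\begin{enumerate}[label=(\arabic*)]
\item On compact time intervals, and for all $p<\infty$, the norms of the $Z_\eps$ are bounded in $L^p(\P)$, and $Z_\eps\to Z_0$ in $L^p(\P)$.
\item For $\eps>0$, the model $Z_\eps$ is the canonical lift of $(\Re\Psi_\eps,\Im\Psi_\eps)$, renormalised on the trees of total charge zero, and the resulting counterterms cancel in the equation. That is, write
\[
\mathbf F(U)=\lambda\big(\Xi_c\sin(\beta U)+\Xi_s\cos(\beta U)\big).
\]
If $U$ is a modelled distribution of order greater than $\alpha$ whose non-polynomial part is that of $\mathcal I\mathbf F(U)$, then $\cR\mathbf F(U)=\lambda\Im(\Psi_\eps e^{i\beta\cR U})$.
\end{enumerate}
\end{theorem}

In \cite{CHS} this is written for the complex noises $\Psi_\eps,\overline{\Psi}_\eps$ and for $\lambda=1$. The identity in (2) is a pointwise algebraic computation of the type described in \cite{BCCH}. A neutral tree of negative homogeneity carries at most one polynomial factor, which is spatial. If it carries one, its constant vanishes by parity. If it carries none, its counterterm is opposite to that of the tree with all charges reversed. Neither cancellation depends on $\lambda$ or on the polynomial part of $U$.

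\begin{proof}[Proof of Proposition \ref{P:local}]
Choose the subsequence so that $(Z_{\eps_k},\Phi_{\eps_k},g_{\eps_k})$ is within $2^{-k}$ of its limit in $L^k(\P)$, on a fixed large time interval $I\supset[0,2]$. By stationarity, the convergence then holds almost surely on all compact intervals. Let $N_j$ be one plus the supremum over $k$ of the norms of these three objects on $j+I$. These variables are identically distributed and have moments of all orders.

Fix $\gamma\in(\max(\alpha,1),2)$. We work on $(s,s+\delta]\times\T^2$, with $\delta\leq1$, in the weighted spaces $\cD^{\gamma,\eta}$ of \cite[Definition 6.2]{H14} with singular hyperplane $\{t=s\}$. We take $\eta>\gamma-2$, and we choose all exponents so as to avoid integer values in the Schauder estimates. Let $\cT$ be the Taylor lift of order $\gamma$. Let $G$ be the inverse of $\partial_t-\frac12\Delta$ with zero data at time $s$, and let $\mathcal G$ be its counterpart on modelled distributions. We need three estimates.

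\smallskip
\textbf{The linear terms.} If $f$ is bounded, then the function $\int_s^tS_{t-\tau}f(\tau)\,d\tau$, its gradient and its parabolic $\gamma$-H\"older seminorm up to time $t$ are bounded by $C\norme{f}_\infty$ times $t-s$, $(t-s)^{1/2}$ and $(t-s)^{1-\gamma/2}$ respectively. Its lift thus has norm at most $C\delta\norme{f}_\infty$ in $\cD^{\gamma,0}$. Together with \cite[Lemma 7.5]{H14} for the initial condition, this gives
\begin{equation}\label{E:lift}
\norme{\cT w[x,f]}_{\gamma,\eta}\leq C\,[x,f]_\delta.
\end{equation}
In the same way, since $\eta>\gamma-2$,
\begin{equation}\label{E:liftg}
\norme{\cT Gf}_{\gamma,0}\leq C\delta^{1+\eta/2}\sup_t\norme{f(t)}_\eta.
\end{equation}

\smallskip
\textbf{The nonlinearity.} The sector generated by the polynomials and the range of $\mathcal I$ is function-like, with smallest positive homogeneity $\min(1,2-\alpha)$. In the estimates for the composition of $U$ with a smooth function (see \cite[Theorem 4.16 and Proposition 6.13]{H14}, and \cite{HP} for the comparison of two models), each term is a derivative of that function times a product of components or increments of $U$. The number of factors is at most an integer $n_0=n_0(\alpha,\gamma)$, also in the estimates for differences.

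All derivatives of the sine and the cosine are bounded. Compared with the case $\eta=0$, each factor therefore costs only an extra $(t-s)^{\eta/2}$. After multiplying by the noises \cite[Proposition 6.12]{H14}, we see that
\[
\mathbf F:\cD^{\gamma,\eta}\longrightarrow\cD^{\gamma-\alpha,\,n_0\eta-\alpha}
\]
is locally Lipschitz, jointly in $U$ and in the model. Its bounds are polynomial in the norms of both.

\smallskip
\textbf{Integration.} We require $\eta$ to be so close to $0$ that $n_0\eta-\alpha>-2$. This and $\eta>\gamma-2$ are the only restrictions on its size. By \cite[Theorem 7.1 and Lemma 7.3]{H14}, there is $\kappa\in(0,1/4)$ such that
\[
\norme{\mathcal G H}_{\gamma,0}\leq C\delta^{2\kappa}\norme{H}_{\gamma-\alpha,\,n_0\eta-\alpha},
\]
where $C$ is polynomial in the norm of the model.

\smallskip
Now let $\eps\in\{\eps_k\}\cup\{0\}$, with $g_0=g$, and let $w=w[x,f]$. On the unit ball of $\cD^{\gamma,0}$, consider the map
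\[
\mathcal M(W)=\mathcal G\,\mathbf F(\cT w+W)+\cT G\big(g_\eps-m\cR W\big).
\]
We have $AN_j\geq2$, so constants can be absorbed into powers of $AN_j$. By the three estimates, there is $q_0$ such that $(AN_j)^{q_0}\delta^{2\kappa}$ bounds the norm of $\mathcal M(W)$. It also bounds the Lipschitz constants of $\mathcal M$ with respect to $W$ and, by \eqref{E:lift}, with respect to the data.

Take $q=(q_0+1)/\kappa$. For $\delta\leq(AN_j)^{-q}$, this bound is at most $\delta^\kappa/2$. Hence $\mathcal M$ has a unique fixed point $W$, and the fixed points for two sets of data satisfy
\begin{equation}\label{E:fixed}
\norme{W}_{\gamma,0}\leq\delta^\kappa,\qquad\norme{W-W'}_{\gamma,0}\leq\delta^\kappa\,[x-x',f-f']_\delta.
\end{equation}

For $\eps>0$, Theorem \ref{T:CHS}(2) applied to $U=\cT w+W$ shows that $r=\cR W$ is a mild solution of
\[
\cL r=\lambda\Im\big(\Psi_\eps e^{i\beta(w+r)}\big)+g_\eps,\qquad r(s)=0.
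\]
By uniqueness, $r=r_\eps[x,f]$. Since $\cR W$ is the coefficient of $\1$ in $W$, its supremum is at most $\norme{W}_{\gamma,0}$. So \eqref{E:fixed} proves (a) and (b).

Finally, under the assumptions of (c), we have $f_k\to f$ in $L^p$ for every $p<\infty$. For large $p$, convolution with the heat kernel maps $L^p$ continuously into the parabolic H\"older space of order $\gamma$. Together with \eqref{E:lift}, this gives $\cT w[x_k,f_k]\to\cT w[x,f]$ in $\cD^{\gamma,\eta}$. The maps $\mathcal M$ are uniform contractions that depend continuously on $\cT w$, on the model and, by \eqref{E:liftg}, on $g_\eps$. Their fixed points therefore converge to the one associated with $(Z_0,g,x,f)$, which proves (c).
\end{proof}

\end{document}
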